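\documentclass[preprint,12pt]{elsarticle}

\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\reg}{\mathrm{reg}}

\journal{}

\begin{document}

\begin{frontmatter}

\title{Linearization of H\"older($\alpha$), coarse and uniform embeddings between Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that nonlinear embeddings of Banach spaces of nontrivial type can be linearized up to interpolation, whatever the target. If $X$ has type $p>1$ and finitely H\"older$(\alpha)$ embeds into a Banach space $U$, then for every $\theta<\frac{p-1}{p-\alpha}$, $X$ is a linear quotient of a real interpolation space $(A_0,A_1)_{\theta,2}$ with $A_1$ finitely representable in $\ell_2(U)$. For coarse and uniform embeddings the same holds with $\alpha=0$. The threshold is optimal for all $p$ and $\alpha$.

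Consequently, every vector-valued operator inequality passes from $U$ to $X$ with a sharp loss. Among spaces of nontrivial type, uniform curvedness and the property of being a subquotient of a $\theta$-Hilbertian space are preserved under coarse and uniform embeddings. We also obtain a superreflexive, uniformly curved space of type $2$ which embeds coarsely or uniformly into no UMD space.
\end{abstract}

\begin{keyword}
H\"older($\alpha$) embeddability \sep coarse embeddability \sep interpolation \sep UMD \sep Borel reducibility
\MSC 46B80 \sep 46B70 \sep 46B85 \sep 03E15
\end{keyword}

\end{frontmatter}

\section{Introduction}

For a separable Banach space $X$, let $E(X,a)$ be the equivalence relation $X^{\mathbb N}/\ell_a(X)$. Extending work of R. Dougherty and G. Hjorth \cite{DH}, L. Ding \cite{ding} proved that if $E(X,a)\le_B E(Y,b)$, then $X$ finitely H\"older$(\frac ab)$ embeds into $\ell_b(Y)$. This leads to a basic problem of nonlinear Banach space theory: what does a H\"older, coarse or uniform embedding of $X$ into $U$ say about the linear structure of $X$?

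Two cases are well understood. Lipschitz embeddings can be differentiated, and they give crude finite representability \cite{HM}. If $U$ is a Hilbert space, then positive definite functions give a linear embedding of $X$ into $L_0$ \cite{AMM,randri}. Neither method applies to a general target when $\alpha<1$, and here invariants have been treated one at a time. Ding showed that $p(X)\ge\alpha p(U)$, where $p(X)$ is the supremum of the types of $X$. M. Mendel and A. Naor \cite{MN} showed that the cotype of $X$ is controlled by that of $U$ when $U$ has nontrivial type. By a theorem of N. Kalton \cite{kalton}, reflexivity, and hence superreflexivity, passes from $U$ to $X$ when $X$ has nontrivial type.

We give a linearization theorem which puts no restriction on the target. For a real matrix $T=(t_{ij})$, let $\|T\|_X$ be its norm as a map $\ell_2^n(X)\to\ell_2^m(X)$, and let $\|T\|_{\reg}$ be the norm of $(|t_{ij}|):\ell_2^n\to\ell_2^m$. The bound $\|T\|_X\le\|T\|_{\reg}$ holds in every Banach space. Type, uniform convexifiability, the UMD property and many other local properties are improvements of this bound for particular matrices. By a {\it $\theta$-interpolation space over $U$} we mean a real interpolation space $(A_0,A_1)_{\theta,2}$, where $A_1$ is finitely representable in $\ell_2(U)$ and $A_0$ is arbitrary.

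\begin{theorem}\label{main}
Let $X$ be a Banach space of type $p\in(1,2]$ which finitely H\"older$(\alpha)$ embeds into a Banach space $U$, where $\alpha\in(0,1]$. Put
$$\eta=\frac{p-1}{p-\alpha}.$$
\begin{enumerate}
\item[(1)] There is $C>0$ such that $\|T\|_X\le C\|T\|_{\reg}^{1-\eta}\|T\|_U^{\eta}$ for every matrix $T$.
\item[(2)] For every $\theta\in(0,\eta)$, $X$ is isomorphic to a quotient of a $\theta$-interpolation space over $U$.
\end{enumerate}
\end{theorem}

Since $\eta$ stays away from $0$ as $\alpha\to0$, one may expect a result which does not depend on the moduli of the embedding.

\begin{theorem}\label{coarse}
If a Banach space $X$ of type $p\in(1,2]$ embeds coarsely or uniformly into a Banach space $U$, then (1) and (2) hold for every $\eta\in(0,1-\frac1p)$.
\end{theorem}

Applied to Rademacher sums, Theorem \ref{main} gives exactly Ding's inequality $p(X)\ge\alpha p(U)$. In fact the exponents are optimal in the whole range.

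\begin{theorem}\label{sharp}
Let $p\in(1,2]$, $\alpha\in(0,1)$ and $\frac{p-1}{p-\alpha}<\eta<1$. There are Banach lattices $X,U$ such that $X$ has type $p$ and H\"older$(\alpha)$ embeds into $U$, while both (1) and (2) fail for this $\eta$. In particular, Theorem \ref{coarse} fails for $\eta>1-\frac1p$.
\end{theorem}

Once the target is allowed to range over an interpolation class, nonlinear embeddability has an exact linear description.

\begin{theorem}\label{equiv}
Let $X,U$ be Banach spaces, with $X$ of nontrivial type. The following conditions are equivalent:
\begin{enumerate}
\item[(1)] $X$ embeds coarsely into a quotient of an interpolation space over $U$;
\item[(2)] $X$ embeds uniformly into a quotient of an interpolation space over $U$;
\item[(3)] $X$ is linearly isomorphic to a quotient of an interpolation space over $U$;
\item[(4)] for some $C>0$ and $\theta\in(0,1)$, all matrices satisfy $\|T\|_X\le C\|T\|_{\reg}^{1-\theta}\|T\|_U^\theta$.
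\end{enumerate}
\end{theorem}

When $U=\ell_2$, such operator inequalities are the subject of G. Pisier's memoir \cite{pisier} on uniformly curved and $\theta$-Hilbertian spaces. We shall see that, among spaces of nontrivial type, both of his classes are closed under coarse and uniform embeddability. Our last result uses the value of the exponent.

\begin{theorem}\label{umd}
There is a separable, superreflexive, uniformly curved Banach space of type $2$ which does not embed coarsely or uniformly into any UMD space.
\end{theorem}

None of the invariants listed above detects this. Neither do expanders, since they do not embed coarsely into uniformly curved spaces \cite{pisier}.

The proofs begin by making the embedding translation invariant. This averaging is standard; see \cite{AMM,NP} and, for general Banach spaces, C. Rosendal \cite{rosendal}. The main step is to show that the inverse of the averaged embedding extends to a H\"older continuous {\it affine} map on the convex hull of the image of the unit ball. We obtain this by applying the law of large numbers to convolution powers. An isometric ancestor of this step is T. Figiel's theorem \cite{figiel} that an isometric embedding fixing $0$ has a linear left inverse. For related comparisons between operator norms and nonlinear spectral gaps of stochastic matrices, see A. Naor \cite{naor}.

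Section 2 fixes notation. Section 3 treats the linear side of the problem. Theorems \ref{main}, \ref{coarse} and \ref{equiv} are proved in section 4, and Theorem \ref{sharp} in section 5. Section 6 gives the applications, including Theorem \ref{umd}, and section 7 discusses the limits of the results.

\section{Basic notation}

Banach spaces are real and nonzero. Complex spaces are regarded as real ones. We write $B_X$ for the closed unit ball of $X$, and $p'=\frac{p}{p-1}$.

Let $\rho,\omega:[0,+\infty)\to[0,+\infty)$ be nondecreasing. We say that $X$ {\it finitely embeds into $U$ with moduli $(\rho,\omega)$} if every finite $F\subseteq X$ admits a map $f:F\to U$ with
$$\rho(\|x-y\|)\le\|f(x)-f(y)\|\le\omega(\|x-y\|)\qquad(x,y\in F).$$
Finite H\"older$(\alpha)$ embeddability is the case $\rho(t)=t^\alpha/A$, $\omega(t)=At^\alpha$, where $A\ge1$. A coarse embedding provides moduli with $\rho(t)\to+\infty$ as $t\to+\infty$. A uniform embedding provides moduli with $\rho(t)>0$ for $t>0$ and $\omega(t)\to0$ as $t\to0$. Only these finite versions will be used.

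If $X$ has type $p$, then by symmetrization there is $\kappa\ge1$ such that
\begin{equation}\label{lln}
\mathbb E\Big\|\sum_{j=1}^m(\xi_j-\mathbb E\xi_j)\Big\|\le\kappa m^{1/p}
\end{equation}
for independent, finitely valued random vectors $\xi_1,\dots,\xi_m$ in $B_X$.

\begin{definition}
Let $\theta\in(0,1]$. We say that $X$ is {\it $\theta$-dominated} by $U$ if there is $C>0$ such that $\|T\|_X\le C\|T\|_{\reg}^{1-\theta}\|T\|_U^\theta$ for every matrix $T$.
\end{definition}

Let $\mathcal F(U)$ be the class of Banach spaces finitely representable in $\ell_2(U)$. It contains the ultrapowers of $\ell_2(U)$ and is closed under $\ell_2$-sums. We have $\|T\|_Z\le\|T\|_U$ if $Z\in\mathcal F(U)$, and also if $Z$ is a quotient of $U$.

For a compatible couple $(A_0,A_1)$ with norms $\|\cdot\|_0,\|\cdot\|_1$, and $\theta\in(0,1)$, we norm $(A_0,A_1)_{\theta,2}$ by
$$\|z\|^2=\int_0^\infty t^{-2\theta}K(t,z)^2\,\frac{dt}{t},\qquad
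K(t,z)^2=\inf_{z=z_0+z_1}\big(\|z_0\|_0^2+t^2\|z_1\|_1^2\big).$$
We use the following standard estimates (see \cite{BL}), the second one for $z\in A_0\cap A_1$:
\begin{equation}\label{K}
K(t,z)\le 2t^\theta\|z\|,\qquad \|z\|\le c_\theta\|z\|_0^{1-\theta}\|z\|_1^\theta.
\end{equation}
With our choice of $K$, interpolation commutes isometrically with finite $\ell_2$-sums. Hence
\begin{equation}\label{interp}
\|T\|_{(A_0,A_1)_{\theta,2}}\le\|T\|_{A_0}^{1-\theta}\|T\|_{A_1}^\theta.
\end{equation}
In particular, a quotient of a $\theta$-interpolation space over $U$ is $\theta$-dominated by $U$.

\section{Liftings of the unit ball}

The following notion links embeddings with interpolation.

\begin{definition}
Let $\eta\in(0,1]$. An {\it $\eta$-lifting of $X$ over $U$} is a bounded map $\Phi:B_X\to Z$, where $Z\in\mathcal F(U)$, for which there is $C>0$ such that
\begin{equation}\label{lift}
\Big\|\sum_ja_jx_j\Big\|\le C\Big(\sum_j|a_j|\Big)^{1-\eta}\Big\|\sum_ja_j\Phi(x_j)\Big\|^\eta
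\end{equation}
for all finite families $x_j\in B_X$, $a_j\in\mathbb R$.
\end{definition}

\begin{lemma}\label{linear}
If $X$ has an $\eta$-lifting over $U$, then $X$ is $\eta$-dominated by $U$, and for every $\theta\in(0,\eta)$ it is isomorphic to a quotient of a $\theta$-interpolation space over $U$.
\end{lemma}

{\bf Proof.} We may assume that $\Phi$ takes values in $B_Z$. Given $u_1,\dots,u_n\in X$, write $u_j=\lambda_jx_j$ with $\lambda_j=\|u_j\|$ and $x_j\in B_X$. By (\ref{lift}), for each $i$,
$$\Big\|\sum_jt_{ij}u_j\Big\|\le C\Big(\sum_j|t_{ij}|\lambda_j\Big)^{1-\eta}\Big\|\sum_jt_{ij}\lambda_j\Phi(x_j)\Big\|^\eta.$$
Taking the $\ell_2$-norm in $i$ and using H\"older's inequality, we get $\|T\|_X\le C\|T\|_{\reg}^{1-\eta}\|T\|_Z^\eta$. This proves the first assertion.

Let $\widehat\Phi:\ell_1(B_X)\to Z$ and $\beta:\ell_1(B_X)\to X$ be the bounded operators with $\widehat\Phi e_x=\Phi(x)$ and $\beta e_x=x$. Let $A_1=Z$, and let $A_0$ be the range of $\widehat\Phi$ with the quotient norm. Inequality (\ref{lift}) extends by continuity to $\ell_1(B_X)$. Thus $\beta$ vanishes on the kernel of $\widehat\Phi$, and induces a bounded surjection $Q:A_0\to X$ with
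$$\|Qz\|\le C\|z\|_0^{1-\eta}\|z\|_1^\eta\qquad(z\in A_0).$$

Let $z\in(A_0,A_1)_{\theta,2}$. By (\ref{K}) there are $z_k\in A_0$, $k\ge0$, such that
\begin{equation}\label{approx}
\|z_k\|_0\le M2^{k\theta},\qquad\|z-z_k\|_1\le M2^{k(\theta-1)},
\end{equation}
with $M=3\|z\|$. Then $\|Q(z_{k+1}-z_k)\|\le3CM2^{k(\theta-\eta)}$. Since $\theta<\eta$, the sequence $(Qz_k)$ converges, and the norm of its limit is at most a constant times $\|z\|$. The same estimate shows that any two sequences satisfying (\ref{approx}), with any constants $M$, give the same limit. Therefore $z\mapsto\lim_kQz_k$ is a bounded linear operator from $(A_0,A_1)_{\theta,2}$ to $X$. It extends $Q$, so it is onto. \hfill$\Box$

\medskip
At the cost of an arbitrarily small loss in the exponent, a lifting can be built one scale at a time.

\begin{lemma}\label{scales}
Let $\eta\in(0,1]$ and $C>0$. Suppose that for every integer $k\ge0$ there are $Z_k\in\mathcal F(U)$ and $\Phi_k:B_X\to B_{Z_k}$ such that, whenever $x_j\in B_X$ and $\sum_j|a_j|=1$,
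$$\Big\|\sum_ja_j\Phi_k(x_j)\Big\|<2^{-k}\ \Longrightarrow\ \Big\|\sum_ja_jx_j\Big\|\le C2^{-k\eta}.$$
Then $X$ has a $\theta$-lifting over $U$ for every $\theta\in(0,\eta)$.
\end{lemma}

{\bf Proof.} Write $\theta=\eta/(1+\gamma)$ with $\gamma>0$. Define $\Phi(x)=(2^{-\gamma k}\Phi_k(x))_{k\ge0}$, with values in the $\ell_2$-sum of the $Z_k$. This map is bounded. It suffices to check (\ref{lift}) when $\sum_j|a_j|=1$. Put $x=\sum_ja_jx_j$ and $s=\|\sum_ja_j\Phi(x_j)\|$.

If $s\ge1$, then $\|x\|\le1\le s^\theta$. If $s<2^{-(1+\gamma)k}$, the hypothesis gives $\|x\|\le C2^{-k\eta}$. So $x=0$ when $s=0$. When $0<s<1$, the largest such $k$ gives $\|x\|\le2^\eta Cs^\theta$. \hfill$\Box$

\medskip
The next lemma is needed only for Theorem \ref{equiv}. Its proof is a duality and change of density argument of the kind used in \cite{pisier} for $U=\ell_2$.

\begin{lemma}\label{dual}
If $X$ is $\eta$-dominated by $U$, then $X$ has a $\theta$-lifting over $U$ for every $\theta\in(0,\eta)$.
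\end{lemma}

{\bf Proof.} Let $C$ be the domination constant. Fix $\varepsilon=2^{-k}$ and a finite set $F=\{x_1,\dots,x_n\}\subseteq B_X$. Choose $x_1^*,\dots,x_m^*\in B_{X^*}$ such that $\|x\|\le2\max_i|x_i^*(x)|$ on the span of $F$.

Put $V=\ell_2(U)$, and let $\mathcal K$ be the set of $m\times n$ matrices $(z_i^*(z_j))$ with $z_j\in B_V$, $z_i^*\in B_{V^*}$. It is symmetric, and it is convex because $V\oplus_2V$ is isometric to $V$. For a matrix $c$, put $h(c)=\sup_{K\in\mathcal K}\sum c_{ij}K_{ij}$. We claim that
\begin{equation}\label{support}
\sum_{i,j}c_{ij}x_i^*(x_j)\le3C\varepsilon^\eta\Big(\sum_{i,j}|c_{ij}|+\varepsilon^{-1}h(c)\Big).
\end{equation}

By homogeneity, assume that the expression in parentheses equals $1$. For $z_j\in V$ and $z_i^*\in V^*$, consider the affine function
$$(\mu,\nu)\mapsto\frac\varepsilon2\Big(\sum_j\mu_j\|z_j\|^2+\sum_i\nu_i\|z_i^*\|^2\Big)-\sum_{i,j}c_{ij}z_i^*(z_j)$$
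of two probability vectors. Its maximum is nonnegative, since $h(c)\le\varepsilon$. Taking direct sums, we see that these functions form a convex cone. By the minimax theorem, there is one pair $(\mu,\nu)$ at which all of them are nonnegative. Put
$$\mu_j'=\mu_j+\frac1n+\sum_i|c_{ij}|,\qquad\nu_i'=\nu_i+\frac1m+\sum_j|c_{ij}|,\qquad t_{ij}=\frac{c_{ij}}{\sqrt{\nu_i'\mu_j'}}.$$
The choice of $(\mu,\nu)$ gives $\|T\|_U\le\varepsilon$, and the Cauchy--Schwarz inequality gives $\|T\|_{\reg}\le1$. Both $\mu'$ and $\nu'$ have total mass at most $3$. Therefore
$$\sum_{i,j}c_{ij}x_i^*(x_j)=\sum_{i,j}t_{ij}\sqrt{\nu_i'}\,x_i^*\Big(\sqrt{\mu_j'}\,x_j\Big)\le3\|T\|_X\le3C\varepsilon^\eta,$$
which proves (\ref{support}).

Let $\mathcal B$ be the set of matrices with entries in $[-1,1]$. By (\ref{support}) and separation, $(x_i^*(x_j))$ lies in the closure of $3C\varepsilon^\eta(\mathcal B+\varepsilon^{-1}\mathcal K)$, hence in $4C\varepsilon^\eta(\mathcal B+\varepsilon^{-1}\mathcal K)$. So there are $z_1,\dots,z_n\in B_V$ such that
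$$\Big\|\sum_ja_jx_j\Big\|\le8C\varepsilon^\eta\Big(\sum_j|a_j|+\varepsilon^{-1}\Big\|\sum_ja_jz_j\Big\|\Big)$$
for all scalars $a_j$. Take the ultraproduct of the maps $x_j\mapsto z_j$ along an ultrafilter containing all tails of the directed set of finite subsets of $B_X$. We obtain a map $\Phi_k$ as in Lemma \ref{scales}, with constant $16C$. \hfill$\Box$

\section{Linearization of embeddings}

Let $M_0(X)$ be the space of finitely supported real measures on $X$ with total mass zero. We write $\delta_x$ for the Dirac measure at $x$ and $*$ for convolution. We first record the averaging construction in the form that we need.

\begin{lemma}\label{average}
If $X$ finitely embeds into $U$ with moduli $(\rho,\omega)$, then there are $Z\in\mathcal F(U)$ and a linear map $J:M_0(X)\to Z$ such that
\begin{enumerate}
\item[(i)] $\rho(\|x-y\|)\le\|J(\delta_x-\delta_y)\|\le\omega(\|x-y\|)$ for $x,y\in X$;
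\item[(ii)] $\|J(\sigma*\delta_y)\|=\|J\sigma\|$ for $\sigma\in M_0(X)$ and $y\in X$.
\end{enumerate}
\end{lemma}

{\bf Proof.} Consider the pairs $i=(F,\varepsilon)$, where $0\in F\subseteq X$, $F$ is finite and $\varepsilon>0$. Direct them by increasing $F$ and decreasing $\varepsilon$, and let $\mathfrak A$ be an ultrafilter containing all tails. Since $X$ is an abelian group, there is a nonempty finite set $S_i\subseteq X$ with $|(S_i+y)\triangle S_i|\le\varepsilon|S_i|$ for $y\in F$. Choose $f_i:S_i+F\to U$ with moduli $(\rho,\omega)$. If $\sigma$ is supported in $F$, put
$$J_i\sigma=|S_i|^{-1/2}\Big(\sum_x\sigma(x)f_i(s+x)\Big)_{s\in S_i}\in\ell_2(U),$$
and otherwise put $J_i\sigma=0$. As $\sigma$ has total mass zero, each inner sum has norm at most $M_\sigma=\sum_x|\sigma(x)|\omega(\|x\|)$. Thus $J\sigma=(J_i\sigma)_{\mathfrak A}$ defines a linear map into $Z=(\ell_2(U))_{\mathfrak A}$, and (i) holds.

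Suppose that $F$ contains $y$ and the supports of $\sigma$ and $\sigma*\delta_y$. If $s,s+y\in S_i$, then the entry of $J_i(\sigma*\delta_y)$ at $s$ equals the entry of $J_i\sigma$ at $s+y$. So the squared norms of these two vectors differ by at most $\varepsilon\max\{M_\sigma,M_{\sigma*\delta_y}\}^2$. This gives (ii). \hfill$\Box$

\medskip
Let $\mu,\nu$ be finitely supported probability measures on $X$, with barycenters $x,y$. For every integer $m\ge1$,
$$\mu^{*m}-\nu^{*m}=\sum_{j=0}^{m-1}(\mu-\nu)*\mu^{*j}*\nu^{*(m-1-j)}.$$
By (ii) and convexity, $\|J(\mu^{*m}-\nu^{*m})\|\le m\|J(\mu-\nu)\|$. If $S_m,S_m'$ are random vectors with laws $\mu^{*m},\nu^{*m}$, it follows that
\begin{equation}\label{key}
\begin{split}
\|J(\delta_{mx}-\delta_{my})\|\le{}& m\|J(\mu-\nu)\|\\
&+\mathbb E\|J(\delta_{S_m}-\delta_{mx})\|+\mathbb E\|J(\delta_{S'_m}-\delta_{my})\|.
\end{split}
\end{equation}
This is the central inequality. The distance between $mx$ and $my$ grows linearly in $m$, while by (\ref{lln}) the fluctuations of $S_m$ and $S_m'$ are $O(m^{1/p})$.

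Given $x_j\in B_X$ and scalars with $\sum_j|a_j|=1$, we shall use the probability measures
\begin{equation}\label{munu}
\mu=\sum_j\big(a_j^+\delta_{x_j}+a_j^-\delta_0\big),\qquad\nu=\sum_j\big(a_j^-\delta_{x_j}+a_j^+\delta_0\big).
\end{equation}
They satisfy $\mu-\nu=\sum_ja_j(\delta_{x_j}-\delta_0)$, and their barycenters are at distance $d=\|\sum_ja_jx_j\|\le1$.

\medskip
{\bf Proof of Theorem \ref{main}.} Take $J$ from Lemma \ref{average}, with $\rho(t)=t^\alpha/A$ and $\omega(t)=At^\alpha$. By Lemma \ref{linear}, it is enough to show that the bounded map $\Phi(x)=J(\delta_x-\delta_0)$ on $B_X$ is an $\eta$-lifting.

Let $\mu,\nu,d$ be as in (\ref{munu}). We may assume $d>0$. By (\ref{key}), (\ref{lln}) and the concavity of $t^\alpha$,
$$\frac{(md)^\alpha}{A}\le m\|J(\mu-\nu)\|+2A\kappa^\alpha m^{\alpha/p}.$$
Put $L=(4A^2)^{1/\alpha}\kappa$, and choose an integer $m$ with
$$(L/d)^{p'}\le m\le2(L/d)^{p'}.$$
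Then $md\ge Lm^{1/p}$, so $2A\kappa^\alpha m^{\alpha/p}\le(md)^\alpha/(2A)$. Consequently,
$$\Big\|\sum_ja_j\Phi(x_j)\Big\|=\|J(\mu-\nu)\|\ge\frac{d^\alpha m^{\alpha-1}}{2A}\ge c\,d^{\,\alpha+(1-\alpha)p'},$$
where $c>0$ depends only on $A,\alpha,p,\kappa$. Since $\alpha+(1-\alpha)p'=1/\eta$, this is (\ref{lift}). \hfill$\Box$

\medskip
{\bf Proof of Theorem \ref{coarse}.} In both cases there are $t_0,t_1>0$ with $\rho(t_1)\ge5\omega(t_0)>0$. Take $J$ from Lemma \ref{average}, precompose it with the dilation of $X$ by $t_0$, and divide it by $\omega(t_0)$. The resulting map, still denoted by $J$, satisfies (ii), and hence (\ref{key}). With $R=t_1/t_0$, we have
$$\|J(\delta_x-\delta_y)\|\le1\ \text{ if }\|x-y\|\le1,\qquad\|J(\delta_x-\delta_y)\|\ge5\ \text{ if }\|x-y\|\ge R.$$
Subdividing a segment, we get $\|J(\delta_x-\delta_y)\|\le1+\|x-y\|$ for all $x,y$.

Fix $k\ge0$. Put $m=2^k$, $t=1/(\kappa m^{1/p})$ and
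$$\Phi_k(x)=J(\delta_{tx}-\delta_0)\qquad(x\in B_X).$$
Since $t\le1$, this map takes values in $B_Z$. Apply (\ref{key}) to the images of the measures (\ref{munu}) under $x\mapsto tx$. By (\ref{lln}), each of the two expectations is at most $2$. So, if $tmd\ge R$, then
$$5\le m\Big\|\sum_ja_j\Phi_k(x_j)\Big\|+4.$$
In other words, $\|\sum_ja_j\Phi_k(x_j)\|<2^{-k}$ implies $d<\kappa R\,2^{-k/p'}$. The theorem now follows from Lemmas \ref{scales} and \ref{linear}. \hfill$\Box$

\medskip
{\bf Proof of Theorem \ref{equiv}.} Clearly (3) implies (1) and (2). Suppose that $X$ embeds coarsely or uniformly into a quotient $W$ of a $\theta$-interpolation space over $U$. By Theorem \ref{coarse}, $X$ is $\eta$-dominated by $W$ for some $\eta>0$. By (\ref{interp}), $W$ is $\theta$-dominated by $U$. Hence $X$ is $\eta\theta$-dominated by $U$, which is (4). Finally, (4) implies (3) by Lemmas \ref{dual} and \ref{linear}. \hfill$\Box$

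\section{Sharpness of the exponent}

Let us first recover Ding's inequality for infinite dimensional $X,U$ with $p(X)>1$. Define $R_n:\ell_2^n\to L_2(\{-1,1\}^n)$ by $R_nu=n^{-1/2}\sum_j\epsilon_ju_j$. Then $\|R_n\|_{\reg}\le1$. If $U$ has type $q$, then $\|R_n\|_U=O(n^{1/q-1})$, while $\|R_n\|_X\ge n^{1/p(X)-1}$ by the Maurey--Pisier theorem. Applying Theorem \ref{main} and letting $p\uparrow p(X)$, we obtain
$$1-\frac1{p(X)}\ge\frac{p(X)-1}{p(X)-\alpha}\Big(1-\frac1q\Big),$$
which says exactly that $p(X)\ge\alpha q$.

To cover all $p$ and $\alpha$ we use martingale transforms. The example is built on the stopping time space, which goes back to H. Rosenthal. That martingale transforms can be unbounded in a superreflexive lattice was discovered by J. Bourgain \cite{bourgain}. The embedding is the usual coordinatewise one, as in \cite{ding}, Theorem 6.3.

\medskip
{\bf Proof of Theorem \ref{sharp}.} Choose $\tau\in(0,\frac1p)$ so close to $\frac1p$ that $\frac{1-\tau}{1-\alpha\tau}<\eta$. Define $s,r\in(1,+\infty)$ by
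$$\tau+\frac{1-\tau}{s}=\frac1p,\qquad r=\frac{s(1-\alpha\tau)}{\alpha(1-\tau)}.$$
Let $\mathcal D$ be the set of dyadic subintervals of $[0,1)$. Let $S$ be the lattice of functions on $\mathcal D$ with norm
$$\|f\|_S=\sup\Big\{\sum_{I\in\mathcal A}|f(I)|:\mathcal A\subseteq\mathcal D\text{ is pairwise disjoint}\Big\}.$$
Let $X=S^\tau\ell_s^{1-\tau}$ be the Calder\'on product, normed by
$$\|f\|_X=\inf\big\{\|g\|_S^\tau\|h\|_s^{1-\tau}:|f|\le|g|^\tau|h|^{1-\tau}\big\}.$$
Convexity and concavity exponents interpolate in such products \cite{pisier79}, so $X$ is $p$-convex and $\frac s{1-\tau}$-concave. Hence $X$ has type $p$ (see \cite{LT}, Section 1.f).

Let $E$ be the lattice with norm $\|f\|_E=\||f|^{1/\alpha}\|_X^\alpha$. Directly from the definitions, $E=S^{\alpha\tau}\ell_r^{1-\alpha\tau}$. Put $U=E(\ell_2)$. By Schoenberg's theorem \cite{schoenberg}, there is $\gamma:\mathbb R\to\ell_2$ with $\gamma(0)=0$ and $\|\gamma(u)-\gamma(v)\|=|u-v|^\alpha$. Then
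$$\|\gamma\circ f-\gamma\circ g\|_U=\|f-g\|_X^\alpha,$$
so $X$ H\"older$(\alpha)$ embeds into $U$.

Let $P_k$ be the conditional expectation with respect to the dyadic intervals of length $2^{-k}$. Regard
$$T_n=\sum_{k=1}^n(-1)^k(P_k-P_{k-1})$$
as a matrix acting on the range of $P_n$ in $L_2[0,1)$. Then $\|T_n\|_{\reg}\le2n$. The norms $\|T_n\|_{\ell_r(\ell_2)}$ are bounded, because $\ell_r(\ell_2)$ is a UMD space. After complexification, Calder\'on's theorem \cite{calderon} identifies $U$ with the complex interpolation space $[S(\ell_2),\ell_r(\ell_2)]_{\alpha\tau}$. Therefore
\begin{equation}\label{upper}
\|T_n\|_U=O(n^{\alpha\tau}).
\end{equation}

For $t\in[0,1)$ and $k\ge1$, let $I_k(t)$ be the dyadic interval of length $2^{-k}$ containing $t$, and let $I_k'(t)$ be the other half of its parent. Define $g(t)=\sum_{k=1}^ne_{I_k(t)}\in X$. The intervals $I_k(t)$ are nested, so $\|g(t)\|_S=1$ and
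$$\|g(t)\|_X\le n^{(1-\tau)/s}.$$
Fix $t$ and $I=I_k'(t)$ with $k\le n$. The $I$-th coordinate of $g$ is the function $1_I$. We have $P_j1_I(t)=2^{j-k}$ for $j<k$, and $P_j1_I(t)=0$ for $j\ge k$. Thus
$$|T_n1_I(t)|=\frac12+\sum_{l=1}^{k-1}(-1)^{l-1}2^{-l-1}\ge\frac12.$$
The family $\mathcal A=\{I_1'(t),\dots,I_n'(t)\}$ is pairwise disjoint. By H\"older's inequality, $\|f\|_X\ge\|f1_{\mathcal A}\|_p$ for every $f\in X$. Hence $\|(T_ng)(t)\|_X\ge\frac12n^{1/p}$, and
\begin{equation}\label{lower}
\|T_n\|_X\ge\tfrac12n^\tau.
\end{equation}

If $X$ is $\theta$-dominated by $U$, then (\ref{upper}) and (\ref{lower}) give $\tau\le1-\theta+\alpha\tau\theta$, that is,
$$\theta\le\frac{1-\tau}{1-\alpha\tau}<\eta.$$
So (1) fails, and by (\ref{interp}) so does (2). For the last assertion, take $\alpha$ small and note that a H\"older$(\alpha)$ embedding is both coarse and uniform. \hfill$\Box$

\section{Applications to curved spaces and UMD spaces}

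Following \cite{pisier}, let $\Delta_X(\varepsilon)$ be the supremum of the norms of $T\otimes\mathrm{id}_X$, where $T$ ranges over the operators between $L_2$-spaces which have norm at most $\varepsilon$ and are contractions for the $L_1$ and $L_\infty$ norms. The space $X$ is {\it uniformly curved} if $\Delta_X(\varepsilon)\to0$ as $\varepsilon\to0$.

Let $\mathcal P$ be the class of complex Banach spaces isomorphic to a quotient of a subspace of an ultraproduct of $\theta$-Hilbertian spaces, in the sense of \cite{pisier}, for some $\theta>0$. Pisier proved that $X\in\mathcal P$ if and only if $\Delta_X(\varepsilon)=O(\varepsilon^\gamma)$ for some $\gamma>0$ (see \cite{pisier}, Corollary 6.7).

\begin{corollary}\label{curved}
Suppose that $X$ has type $p>1$ and embeds coarsely or uniformly into $U$. Then for every $\theta\in(0,1-\frac1p)$ there is $C>0$ such that
$$\Delta_X(\varepsilon)\le C\Delta_U(\varepsilon)^\theta\qquad(\varepsilon>0).$$
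Thus $X$ is uniformly curved if $U$ is. If $X,U$ are complex and $U\in\mathcal P$, then $X\in\mathcal P$.
\end{corollary}

{\bf Proof.} Using conditional expectations, it suffices to consider operators between $L_2$-spaces with finitely many atoms. At the cost of a factor $2$, we may assume that the operator is real. If it contracts the $L_1$ and $L_\infty$ norms, then so does its modulus, and hence $\|T\|_{\reg}\le1$. Now apply Theorem \ref{coarse}. \hfill$\Box$

\medskip
By the recent preprints \cite{sphere,biholder}, there are superreflexive spaces for which $\Delta_X$ has no power decay. So Corollary \ref{curved} does not reduce to the preservation of superreflexivity.

For Theorem \ref{umd} we use the Hilbert matrices $H_N=(h_{ij})_{i,j\le N}$, where $h_{ii}=0$ and $h_{ij}=\frac1{i-j}$ for $i\ne j$. They satisfy $\|H_N\|_{\reg}\le2(1+\log N)$. If $U$ is a UMD space, then $\sup_N\|H_N\|_U<+\infty$ (see \cite{BGM}). We also need the following familiar estimate.

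\begin{lemma}\label{hilbert}
Let $x_1,\dots,x_N\in X$ have norms at most $M$, and let $x_1^*,\dots,x_N^*\in X^*$ have norms at most $M^*$. Suppose that $x_i^*(x_j)=1$ for $j\le i$ and $x_i^*(x_j)=0$ for $j>i$. Then $\|H_N\|_X\ge c\log N/(MM^*)$, where $c>0$ is an absolute constant.
\end{lemma}

{\bf Proof.} We have $x_i^*(\sum_jh_{ij}x_j)=\sum_{j<i}\frac1{i-j}\ge\log i$. Square and sum over $i$. \hfill$\Box$

\medskip
By a theorem of R. C. James \cite{james72}, a space which is not superreflexive contains such systems for every $N$, with $M=1$ and $M^*=2$.

\medskip
{\bf Proof of Theorem \ref{umd}.} Let $W$ be a nonreflexive space of type $2$, as constructed by James \cite{james78}. For $N=2^n$, choose $x_j\in W$ and $x_i^*\in W^*$ as in Lemma \ref{hilbert}, with $M=1$ and $M^*=2$.

Consider the Hilbert space with an orthonormal basis $(e_I)$ indexed by the dyadic subintervals of $\{1,\dots,N\}$. Put $u_j=\sum_{I\ni j}e_I$, and let $v_i$ be the sum of the $e_I$ over the maximal dyadic intervals contained in $\{1,\dots,i\}$. Then $\|u_j\|,\|v_i\|\le\sqrt{n+1}$ and $\langle v_i,u_j\rangle=x_i^*(x_j)$. Define two norms on $\mathbb R^N$ by
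$$\|a\|_0=\Big\|\sum_ja_jx_j\Big\|_W,\qquad\|a\|_1=\Big\|\sum_ja_ju_j\Big\|.$$
Let $X_n$ be the interpolation space of this couple with parameters $(\frac14,2)$, and let $X$ be the $\ell_2$-sum of the $X_n$, $n\ge1$.

Applying (\ref{interp}) to Rademacher sums, we see that $X$ has type $2$. The same inequality shows that $X$ is $\frac14$-dominated by $\ell_2$. In particular $X$ is uniformly curved, and $\|H_N\|_X=O((\log N)^{3/4})$. By Lemma \ref{hilbert} and James's theorem, $X$ is superreflexive.

The unit vectors of $\mathbb R^N$ have norms at most $1$ and $\sqrt{n+1}$ at the two endpoints. The functionals $a\mapsto\sum_{j\le i}a_j$ have norms at most $2$ and $\sqrt{n+1}$. By (\ref{K}), these vectors and functionals all have norm $O(n^{1/8})$ with respect to $X_n$. Lemma \ref{hilbert} therefore gives
$$\|H_{2^n}\|_X\ge c'n^{3/4}$$
for some $c'>0$. If $X$ embedded coarsely or uniformly into a UMD space, then Theorem \ref{coarse}, with $p=2$ and $\eta=\frac13$, would give $\|H_{2^n}\|_X=O(n^{2/3})$. This is a contradiction. \hfill$\Box$

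\medskip
We now return to Borel reducibility.

\begin{corollary}
Let $X,Y$ be separable Banach spaces, with $X$ of type $p>1$, and let $a,b\in[1,+\infty)$. If $E(X,a)\le_BE(Y,b)$, then $X$ is $\eta$-dominated by $\ell_b(Y)$, where $\eta=\frac{p-1}{p-a/b}$. In particular, the space $X$ of Theorem \ref{umd} satisfies $E(X,a)\not\le_BE(Y,b)$ whenever $Y$ is a UMD space and $b>1$.
\end{corollary}

{\bf Proof.} By \cite{ding}, Theorem 1.2 and Lemma 5.2, $X$ finitely H\"older$(\frac ab)$ embeds into $\ell_b(Y)$, and $a\le b$. So Theorem \ref{main} applies. In the second assertion, $\ell_b(Y)$ is a UMD space and $\eta>\frac12$, which contradicts $\|H_{2^n}\|_X\ge c'n^{3/4}$. \hfill$\Box$

\section{Further remarks}

The assumption of nontrivial type cannot be dropped. The space $\ell_1$ H\"older$(\frac12)$ embeds into $\ell_2$, but $\|T\|_{\ell_1}=\|T\|_{\reg}$ for every $T$.

Theorem \ref{equiv} characterizes embeddability into an interpolation class. We do not obtain a characterization of embeddability into a single space, and the converse of Theorem \ref{coarse} is false. Indeed, $\ell_4$ is $\frac12$-dominated by $\ell_2$, but it embeds neither coarsely nor uniformly into $\ell_2$ \cite{MN}.

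Theorems \ref{coarse} and \ref{sharp} leave one exponent undecided.

\begin{question}
If $X$ has type $p>1$ and embeds coarsely into $U$, is $X$ $(1-\frac1p)$-dominated by $U$?
\end{question}

The loss in the exponent is unavoidable for general matrices, but particular invariants may behave better, as cotype does. Uniform convexity is a natural test case.

\begin{question}
Suppose that $X$ has nontrivial type and embeds coarsely into a space with modulus of convexity of power type $q$. Does $X$ have, for every $\varepsilon>0$, an equivalent norm with modulus of convexity of power type $q+\varepsilon$?
\end{question}

\end{document}
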